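# Maximum Flow Time and Two-Sided Unsplittable Rounding with Triply Logarithmic Loss

Claude

*Autonomous unpublished manuscript*

**Abstract.** Morell and Skutella conjectured that a single-source flow can be made unsplittable while changing every arc value by at most the largest demand. A principal motivation is maximum flow time scheduling, where the best published guarantee is $O(\sqrt{\log n})$. We give a randomized polynomial-time $O(\log\log\log n)$-approximation, valid even for unrelated machines. It follows from an algorithm that signs any sequence of 2-sparse vectors with prefix discrepancy $O(\log\log\log n)$. The same algorithm improves the approximation of total flow time, and gives cost-preserving two-sided rounding in the networks that model scheduling. We do not reach a constant.

## 1 Introduction

Dinitz, Garg, and Goemans [DGG99] proved that a single-source flow $x$ can be replaced by an unsplittable flow that exceeds $x$ on each arc by at most the largest demand $d_{\max}$. Morell and Skutella [MS22] conjectured that, in acyclic graphs, the error can be bounded on both sides. Traub, Vargas Koch, and Zenklusen [TVZ23] proved this for planar graphs. They highlight an application, observed by Rohwedder, that needs non-planar networks: maximum flow time.

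In this problem, each of $n$ jobs $j$ has a release time and a processing time $p_{ij}$ on each machine $i$. We assign the jobs to machines so as to minimize the longest time between the release and the completion of a job. Unsplittable flows capture the case $p_{ij}\in\{p_j,\infty\}$. The general case is that of *unrelated machines*.

Bansal and Kulkarni [BK15] gave an $O(\log n)$-approximation. Bansal, Rohwedder, and Svensson [BRS22] reduced the problem to the following conjecture, in which a vector is *2-sparse* if it has at most two nonzero entries.

**Conjecture 1.1** ([BRS22])**.** *Every sequence of 2-sparse vectors in $[-1,1]^m$ can be signed so that all prefix sums have $\ell_\infty$-norm $O(1)$.*

Banaszczyk [Ban12] proved the bound $O(\sqrt{\log n})$ for $n$ vectors, and the online algorithm of Aden-Ali [Ade26] attains it efficiently. This yields an $O(\sqrt{\log n})$-approximation.

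### 1.1 Our results

**Theorem 1.2.** *Given 2-sparse vectors $v_1,\dots,v_n\in[-1,1]^m$, one can compute in expected polynomial time signs $z_t\in\{-1,1\}$ such that*
$$\Big\|\sum_{t\le\tau}z_tv_t\Big\|_\infty=O(\log\log\log n)\qquad\text{for all }\tau.$$

**Theorem 1.3.** *On unrelated machines, maximum flow time has a randomized $O(\log\log\log n)$-approximation. Preemptive, non-migratory total flow time has a randomized $O(\min\{\log n,\log P\}\cdot\log\log\log n)$-approximation, where $P$ is the ratio of the largest to the smallest finite processing time.*

### 1.2 Connections to unsplittable flows

Theorem 1.2 also gives a rounding theorem with costs.

**Theorem 1.4.** *Let $x$ be a fractional assignment of ordered jobs to machines, with $n$ positive entries, sizes $p_{ij}\in[0,p_{\max}]$, and arbitrary costs. In expected polynomial time one can compute an integral assignment $y$ in the support of $x$, of no larger cost, such that for all $i$ and $\tau$,*
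$$\Big|\sum_{j\le\tau}p_{ij}(y_{ij}-x_{ij})\Big|=O(p_{\max}\log\log\log n).$$

Consider a network made of directed paths that share only the source, together with terminals that each receive at most one arc from every path. Suppose all paths meet these arcs in a common order of the terminals. The flow on a path arc is then the load of one machine from a suffix of the jobs. For such networks with $n$ arcs, Theorem 1.4 gives an unsplittable flow of no larger cost and two-sided error $O(d_{\max}\log\log\log n)$.

### 1.3 Further related work

Maximum flow time is NP-hard to approximate below $3/2$ [LST90]. Goemans' cost conjecture with violation exactly $d_{\max}$ was refuted by Rybin; see [BLRT26] for this and for related prefix conjectures.

Guo, Fang, and Lu [GFL26] proved the Komlós conjecture and made it algorithmic. Its prefix version is false: Kintali found unit vectors with prefix discrepancy $\Omega(\sqrt{\log\log n})$; see [KL26]. Hence Theorem 1.2 cannot be extended to all unit vectors.

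We borrow several ideas. Feedback from earlier signs to later ones appears in the self-balancing walk [ALS21]. Our packing step is Young's algorithm [You01], and our contraction resembles the clustering of Baswana and Sen [BS07]. Section 4 is in the spirit of Jones' multiscale length estimates [Jon90] and uses edge swaps as for dynamic Steiner trees [IW91]. Section 5.1 adapts the shattering argument of Beck and Alon [Bec91, Alo91].

### 1.4 Organization of the paper

Section 2 reduces our results to the construction of one cheap *corrector*. Section 3 builds it from a geometric theorem, proved in Section 4, and a balancing theorem, proved in Section 5. Section 6 concludes.

## 2 Overview

We assume that $n$ exceeds a large constant, and set
$$K=\lceil\log\log\log n\rceil,\qquad \beta=(\log\log n)^{-41},\qquad \ell=\big\lceil e^{(\log\log n)^3}\big\rceil .$$
Throughout, *with high probability* means with probability $1-n^{-\omega(1)}$.

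After reversing the sequence, it suffices to bound all suffix sums. We may also assume that
$$v_t=a_te_i-a'_te_j\qquad\text{with } i\ne j \text{ and } a_t,a'_t\in(\tfrac12,1].$$
To achieve this, split each coordinate into copies according to the dyadic size of an entry, its sign, and whether it is the first or second entry of its vector. Rescale each copy, and supply missing entries in fresh coordinates. Undoing the split loses a constant factor, by a geometric series.

### 2.1 Ladders and correctors

The *ladder* $L$ has a source $s$ and one *rung* $t=x_ty_t$ for each vector. The end $x_t$ belongs to coordinate $i$, and $y_t$ to coordinate $j$. Each coordinate has a *rail*, which is a path that runs outward from $s$ through its rung ends in increasing order of $t$.

A *flow* is any real vector $f$ on the edges. Define its boundary $\partial f$ linearly by
$$\partial\mathbf 1_t=a_te_{x_t}-a'_te_{y_t},\qquad \partial \mathbf 1_{x'x}=e_{x'}-e_x,$$
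where $x'x$ is a rail edge with inner end $x'$, and $e_s=0$. If $\partial f=0$ and $f(t)=z_t$ for all rungs, then the rail values of $f$ are exactly the suffix sums. So we seek such a flow with values $\pm1$ on rungs and $O(K)$ on rails.

We fix the signs in the order $n,\dots,1$, and send each rounding error back through rails and undecided rungs. Many correctors share this task.

**Definition 2.1 (Player).** A *player* on a set $S$ of rungs treats them in decreasing order. At $t$ it makes one of two requests, and receives a reply $\xi_t\in[-7,7]$.

- It may request a *mean* $m_t\in[-\beta,\beta]$. Then $\xi_t$ has expectation $m_t$ conditional on the past.
- It may request a *sign* $\sigma_t$. Then $\sigma_t\xi_t\ge0$, and we put $m_t=0$.

Apart from these rules, the replies are adversarial.

**Definition 2.2 (Corrector).** A *corrector* consists of a nonempty set $S$ of rungs, flows $(g_t)_{t\in S}$, capacities $u\ge0$, and a polynomial-time player on $S$, such that:

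1. $g_t$ uses only rails and rungs smaller than $t$, and $\partial(\mathbf 1_t+g_t)=0$;
2. with high probability, $\big|\sum_{t\in S}\xi_tg_t(e)\big|+\beta\,\mathbf 1_S(e)\le u(e)$ for every edge $e$.

Given positive lengths $q$ on rungs and $\mu$ on rail edges, let $q(L)$ and $\mu(L)$ be their totals. Let $\operatorname{cost}(f)$ be the length-weighted $\ell_1$-norm of $f$.

**Theorem 2.3.** *There is a constant $C_0$ with the following property. If a ladder has at most $n$ rungs and $q(L)\ge C_0K\mu(L)$, then one can compute in polynomial time a corrector with $\operatorname{cost}(u)\le q(S)/40$.*

### 2.2 The two ingredients

To build a corrector, we move rung ends to a few nearby nodes, where their errors can cancel. The first ingredient bounds the number of such nodes over all distance scales at once. Let $d_t$ be the shortest-path metric of the rails together with rungs $1,\dots,t$.

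**Theorem 2.4.** *Fix $\Lambda\ge1$. Consider a family of pairs $(x,r)$, called portals, where $r$ is a power of two and $x$ is an end of a rung $t(x)$. Assume that:*

1. *the rung $t(x)$ has length at most $\Lambda r$, and its ends have $d_{t(x)-1}$-distance at least $r$;*
2. *distinct portals $(x,r),(x',r)$ with $t(x)\le t(x')$ satisfy $d_{t(x')-1}(x,x')\ge r$.*

*Then the radii $r$ sum to $O_\Lambda(\mu(L))$.*

The second ingredient provides the cancellation. A *row* is a vector $c\in[-1,1]^S$, and $|c|$ denotes the size of its support.

**Theorem 2.5.** *Suppose $|S|\le n$ and each $t\in S$ lies in the support of at most $(\log\log n)^2$ given rows. There is a polynomial-time player such that, with high probability, every row satisfies*
$$\Big|\sum_tc(t)\xi_t\Big|\le\min\Big\{O\big(\sqrt{K|c|}\big)+\frac{|c|}{(\log\log n)^{40}},\ \ \frac{|c|+\ell^2}{(\log n)^{40}}\Big\}.$$

### 2.3 Cheap correctors suffice

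**Lemma 2.6.** *One can compute in polynomial time correctors $(S_j,g^j,u_j)$ and weights $\alpha_j>0$ such that $\sum_{j:t\in S_j}\alpha_j\ge1$ for every rung $t$, while $\sum_j\alpha_ju_j$ is at most $1$ on rungs and at most $C_0K$ on rails.*

*Proof.* We add weighted correctors one at a time. The *cover* of a rung $t$ is the current value of $\sum_{j:t\in S_j}\alpha_j$. The *load* of an edge $e$ is $\sum_j\alpha_ju_j(e)$, divided by $C_0K$ if $e$ is a rail edge. A rung is *active* while its cover is below $R=3\log(3n)$.

Let $p$ be the probability vector on the $3n$ edges proportional to $e^{\text{load}}$. Let $o$ be the probability vector on active rungs proportional to $e^{-\text{cover}}$, extended by zero. Temporarily delete the rungs with $p_t>2o_t$, merging rail edges at their ends. The remaining rungs have $o$-mass at least $1/2$. So Theorem 2.3 applies with $q=2o$ and $\mu=p/(C_0K)$. Add the resulting corrector with the largest weight $\alpha$ that raises no load or cover by more than $1$.

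This step raises $\log\sum_e e^{\text{load}}$ by at most $2\alpha\operatorname{cost}(u)\le\alpha\,o(S)/10$. It raises $-\log\sum_{\text{active}}e^{-\text{cover}}$ by at least $\alpha\,o(S)/2$. The latter quantity starts at $-\log n$, only increases when rungs become inactive, and is at most $R+1$ just before the last ones do. Hence all loads stay below
$$\log(3n)+(R+1+\log n)/5\le R.$$
Each step raises some load or active cover by $1$, so there are $O(nR)$ steps. Finally, divide all weights by $R$. ∎

*Proof of Theorem 1.2.* Run the players of Lemma 2.6 together, for $t=n,\dots,1$. After they make their requests at $t$, put
$$m=\sum_j\alpha_j\sum_{t'\in S_j,\ t'>t}\xi^j_{t'}g^j_{t'}(t)+\sum_{j:\,t\in S_j}\alpha_jm^j_t .$$
If $|m|>1$, give up; for the analysis, answer each remaining request by its $m^j_t$. This can happen only if a corrector violates Definition 2.2(2), so with high probability it never happens. Otherwise there are two cases.

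- If the players requesting some sign $\sigma$ have total weight $A\ge1/3$, set $z_t=\sigma$. Reply $(\sigma-m)/A$ to these players, and $m_t^j$ to every other player $j$.
- If not, the players requesting a mean have total weight $A\ge1/3$. Draw $z_t\in\{-1,1\}$ with mean $m$. Reply $m_t^j+(z_t-m)/A$ to these players, and $0$ to the others.

These replies obey Definition 2.1. The flow $\sum_j\alpha_j\sum_{t\in S_j}\xi_t^j(\mathbf 1_t+g_t^j)$ has boundary zero and value $z_t$ on each rung $t$. With high probability, its rail values are at most $C_0K$ in absolute value. We check the output and repeat if necessary. ∎

*Proof of Theorem 1.3.* By [BRS22, Theorem 1 and Section 1.1], a polynomial-time algorithm with prefix discrepancy $C$ gives an $O(C)$-approximation for maximum flow time and an $O(C\min\{\log n,\log P\})$-approximation for total flow time. Those reductions call it only on polynomially many 2-sparse vectors of $\ell_1$-norm at most $1$. ∎

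*Proof of Theorem 1.4.* We round bit by bit, as in [LSV86, TVZ23]. Let $h_0=\lceil\log_2n\rceil$. Round all entries down to multiples of $2^{-h_0}$, and give each job's remainder to its cheapest machine in the support. Prefix loads change by at most $p_{\max}$.

For $h=h_0,\dots,1$, pair up within each job the entries that are odd multiples of $2^{-h}$. A pair $\{i,i'\}$ of job $j$ gives the vector $(p_{ij}e_i-p_{i'j}e_{i'})/p_{\max}$. Sign these vectors in job order by Theorem 1.2, and shift $2^{-h}$ within each pair as its sign dictates. If the cost would increase, reverse all signs first. Round $h$ has error $O(2^{-h}Kp_{\max})$. ∎

## 3 Computing a cheap corrector

This section proves Theorem 2.3. Fix $\varepsilon=2^{-14}$. Let $B_0$ be a large integer constant, and put $B_{k+1}=\lfloor B_k^{6/5}\rfloor$. Then $B_{k+1}\ge B_k^{1.1}$, so $3^k\le(\log B_k)^{12}$.

### 3.1 Heights

We first deal with the fact that $a_t$ and $a'_t$ may differ. For a vector $b$ on the nodes, let $\|b\|_t$ be the least cost of a flow with boundary $b$ that uses only rails and rungs $1,\dots,t$. This norm is computed by a linear program.

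For an end $x$ of rung $t$, define its *height* $\pi(x)=\|e_x\|_{t-1}$. Put $\pi^+(x)=\|e_x\|_t\le\pi(x)$ and $\chi_x=e_x/\pi(x)$. Set $\pi(s)=\pi^+(s)=0$.

Every rail edge $x'x$ with inner end $x'$ satisfies $\pi(x)\le\pi^+(x')+\mu(x'x)$. Going outward along a rail, list the values $\pi,\pi^+$ of each node. This sequence starts at $0$ and is nonnegative. So its total increase, and hence its total decrease, is at most the length of the rail. Therefore
$$\sum_x(\pi(x)-\pi^+(x))\le\mu(L),$$
and the new rail lengths $\mu'(x'x)=\mu(x'x)+|\pi(x)-\pi(x')|$ total at most $3\mu(L)$. Interpolate $\pi$ linearly along rail edges, so that it is 1-Lipschitz for $\mu'$.

Let $x,x'$ lie on one rail and belong to rungs at most $t$. Writing $\chi_x-\chi_{x'}=\frac{e_x-e_{x'}}{\pi(x)}+\frac{\pi(x')-\pi(x)}{\pi(x)}\chi_{x'}$ gives
$$\|\chi_x-\chi_{x'}\|_{t-1}\le \operatorname{dist}_{\mu'}(x,x')/\pi(x).\tag{1}$$

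For a rung $t=xy$, let $p=a_t\pi(x)$ and $p'=a'_t\pi(y)$, so that $\partial\mathbf 1_t=p\chi_x-p'\chi_y$. The triangle inequality gives $|a_t\pi^+(x)-a'_t\pi^+(y)|\le q_t$. Hence the rungs with $|p-p'|>2q_t$ have total length at most $\mu(L)$. We will not put these into $S$.

Call any other rung *high* if $\min\{p,p'\}\ge2q_t$, and *low* otherwise. Set $w_t=\min\{p,p'\}$ for high rungs and $w_t=0$ for low ones. Then
$$\partial\mathbf 1_t=w_t(\chi_x-\chi_y)+(p-w_t)\chi_x-(p'-w_t)\chi_y.\tag{2}$$
We call the last two terms *leaks*. Their coefficients have absolute value at most $4q_t$.

A rung has *scale* $r$, a power of two, if $r\le q_t<2r$. A high rung has *band* $H$, a power of two, if $H\le w_t<2H$. In that case $r<H$, and both ends have height in $[H,8H)$. A *class* consists either of the low rungs of one scale, or of the high rungs of one scale and one band.

### 3.2 Finding a dense class

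**Stations.** For each power of two $G$, scan outward along each rail the nodes with height in $[G,2G)$. Such a node becomes a *$G$-station* unless the previous $G$-station on its rail is within $\mu'$-distance $\varepsilon G$. Assign each scanned node to the latest $G$-station.

Each $G$-station is preceded by a rail stretch of $\mu'$-length $\varepsilon G$ with heights in $[G/2,3G]$. For fixed $G$ these stretches are disjoint, and each point is covered for at most three values of $G$. So the sum of $G$ over all stations is $O(\mu(L))$.

Consider a leak at an end $x$ of a rung $t$ of scale $r$. If $\pi(x)\le\varepsilon r$, omit it. Otherwise replace $\chi_x$ by the vector $\chi$ of its station. By (1), the error has $\|\cdot\|_{t-1}$-norm at most $8\varepsilon r$. A $G$-station is used only for scales $r<2G/\varepsilon$, and by at most four classes per scale.

**Portals.** Let $L_H$ be the ladder formed by the rungs of band $H$. Its rungs keep their lengths. A rail edge gets the $\mu'$-distance between its ends, truncated at $H$. Charge each such edge to the outermost part, of length at most $H/2$, of the stretch it represents. Heights there lie in $[H/2,9H]$, so
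$$\sum_H\mu(L_H)=O(\mu(L)).$$

By (1), a rail edge $xx'$ of $L_H$ of length $\lambda<H$ satisfies $\|\chi_x-\chi_{x'}\|_{t-1}\le\lambda/H$ whenever its ends belong to rungs at most $t$. For a rung $t=xy$ of $L_H$, the bounds $|p-p'|\le2q_t$ and $p\ge H$ give $\|\chi_x-\chi_y\|_t\le3q_t/H$. Summing along a shortest path in $L_H$, for ends $x,x'$ of rungs at most $t$ we obtain
$$\|\chi_x-\chi_{x'}\|_{t-1}\le3d_{t-1}(x,x')/H\qquad\text{if }d_{t-1}(x,x')<H.\tag{3}$$

Call a high rung $t$ of scale $r$ *long* if $d_{t-1}(x_t,y_t)>2\varepsilon r$ in $L_H$. Scan the long rungs of each class in increasing order. Assign each end to an earlier portal of the class within $d_{t-1}$-distance $\varepsilon r$. If there is none, make that end a portal of radius $\varepsilon r$. Theorem 2.4 applies in each $L_H$, with $\Lambda=2/\varepsilon$.

In the first term of (2), replace the ends of a long rung by their portals. For other rungs, omit this term. By (3), the error is at most $12\varepsilon r$. Together with the leaks, we have changed (2) by a vector of $\|\cdot\|_{t-1}$-norm at most $28\varepsilon r$.

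For a class $E$ of scale $r_E$, let $N_E$ count the portals and stations it uses. We have shown that $\sum_Er_EN_E=O(\mu(L))$. On the other hand, $\sum_Er_E|E|\ge(q(L)-\mu(L))/2$. If $C_0$ is large enough, some nonempty class therefore satisfies
$$|E|\ge2KB_0^5N_E.\tag{4}$$
Fix this class, its scale $r$, and its band $H$ if it has one.

### 3.3 Contracting the portal graph

In a multigraph with ordered edges, a *move* takes a set of edge ends at a vertex $v$ and slides them to $v'$. It does so along an edge $vv'$ that is smaller than every edge being moved.

**Lemma 3.1.** *Let an edge-ordered multigraph have $M$ edges and at most $M/(KB_0^5)$ vertices. In polynomial time one can discard at most half of the edges and turn the rest into loops, using rounds $k=0,1,\dots$ with $B_k\le M$. Round $k$ consists of at most $2M/(KB_k)$ simultaneous moves, and moves each end at most once.*

*Proof.* Loops are set aside when they arise. In round $k$, write $B=B_k$ and $N=M/(KB^5)$. We maintain that at most $N$ vertices remain.

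First remove bundles of $KB$ parallel edges for as long as possible. In each bundle, discard the smallest edge and use it to turn the others into loops. Fewer than $KB$ edges now join any two vertices.

Split the remaining ends at each vertex into groups of size at most $KB^5$, using at most $3N$ groups in total. In each group, discard the $KB^4$ smallest edges, or all of them if there are fewer. If a group has edges left, then its discarded edges lead to at least $B^3$ distinct vertices, which we call its *candidates*.

Some vertex is a candidate for at least a $B^3/N$ fraction of these groups. So greedily choosing $\lceil N/B^2\rceil$ vertices serves all but an $e^{-B}\le1/B$ fraction of them. Move each served group to a chosen candidate, and discard the edges of the other groups.

If any edge remains, then $N\ge B^3$. Hence at most $N/B\le M/(KB_{k+1}^5)$ vertices remain. The round makes at most $M/(KB)+3N\le2M/(KB)$ moves and discards at most $7M/B$ edges. Finally, $\sum_k7/B_k\le1/2$. ∎

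### 3.4 Proof of Theorem 2.3

If at least half of the rungs in $E$ are not long, let $S$ consist of those. Otherwise, apply Lemma 3.1 to the long rungs, viewed as edges between their portals, and let $S$ consist of those never discarded. In both cases $|S|\ge|E|/4$.

We define rows $c$ on $S$, each with a vector $b_c$ on the nodes.

- A station $x$ has $b_c=8r\chi_x$. The entry $c(t)$ is the coefficient of the leak of $t$ sent to $x$, divided by $8r$.
- A move from $v$ to $v'$ has $b_c=2H(\chi_v-\chi_{v'})$. The entry $c(t)$ is $w_t/(2H)$ if the first end of $t$ is moved, $-w_t/(2H)$ if the second end is moved, and $0$ otherwise.

Every long rung in $S$ ends as a loop, so its moves telescope. Thus
$$\Big\|\partial\mathbf 1_t-\sum_cc(t)b_c\Big\|_{t-1}\le28\varepsilon r\qquad(t\in S).\tag{5}$$

An edge $t=vv'$ present at the start of round $k$ satisfies $\|\chi_v-\chi_{v'}\|_t\le3^k\cdot12r/H$. For $k=0$ this follows from (3) and the bound for rungs preceding it. Each round at most triples the bound, because moves use smaller edges.

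Hence each row has a flow $\varphi_c$ with $\partial\varphi_c=-b_c$ that uses only rails and rungs smaller than all rungs in the support of $c$. Its cost is at most $8r$ for a station, and at most $24\cdot3^kr$ for a move of round $k$. By (5), we can satisfy Definition 2.2(1) with
$$g_t=f_t+\sum_cc(t)\varphi_c,\qquad\operatorname{cost}(f_t)\le28\varepsilon r.$$

There are $O(\log\log n)$ rounds, so Theorem 2.5 supplies a player. Let $\tau_c$ be its bound for row $c$. Definition 2.2(2) then holds with
$$u=\beta\mathbf 1_S+7\sum_t|f_t|+\sum_c\tau_c|\varphi_c|.$$
The first two terms cost at most $(2\beta+196\varepsilon)r|S|\le r|S|/80$.

The supports of the rows of one round have total size at most $2|E|$, and so do those of the station rows. If $B_k\le\ell^2$, the first bound of Theorem 2.5 and Cauchy–Schwarz give
$$\sum_{c\text{ in round }k}\tau_c=O\big(|E|B_k^{-1/2}\big)+2|E|(\log\log n)^{-40}.$$
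By (4), the station rows obey the same estimate with $k=0$. If $B_k>\ell^2$, the second bound of Theorem 2.5 gives $\sum\tau_c\le4|E|(\log n)^{-40}$.

The factors $3^k$ sum to $O((\log\log n)^{36})$ over rounds with $B_k\le\ell^2$, and to $O((\log n)^{12})$ over all rounds. So the last term of $u$ costs
$$O(r|S|)\cdot\Big(\sum_k3^kB_k^{-1/2}+o(1)\Big).$$
For large $B_0$ and $n$, this is at most $r|S|/80$. Since $q(S)\ge r|S|$, the theorem follows. ∎

## 4 The rails pay for all portals

This section proves Theorem 2.4. Constants may depend on $\Lambda$.

Regard edges as line segments, and grow the ladder from $s$. Each rail has a *tip*, initially at $s$. For $t=1,2,\dots$, advance two tips continuously to $x_t$ and $y_t$, and then insert rung $t$. Just before this insertion the current metric is $d_{t-1}$. Distances never increase. Since the graph grows only at its tips, we have:

> $(*)$ If a point is at distance at least $a$ from all tips, then this remains true, and its open ball of radius $a$ never changes.

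### 4.1 Separation at both ends

An *encounter* consists of a moment, two tips $x,y$, and a radius $r$ that is a power of two. We require $x$ and $y$ to be at distance at least $r$ at that moment. We also require them to be within $\Lambda r$, either then or after one further rung is inserted with no tip moving. A family of encounters is *separated* if, for any two of equal radius $r$, the two pairs of points are at distance at least $r$ at the later of the two moments.

**Lemma 4.1.** *The radii of a separated family of encounters sum to $O(\mu(L))$.*

*Proof.* Every radius is at most $\mu(L)$, and for each $r$ at most one encounter has a point closer than $r/2$ to $s$. We discard these encounters, losing at most $2\mu(L)$.

**Isolating a tip.** For an encounter, put $u_0=0$ and $u_k=u_{k-1}+r/(10k^2)<r/6$. Its *type* is the least $k\ge1$ for which one of its points, say $x$, has at most $2^k$ tips within distance $u_k$. Both $x$ and $y$ then have at least $2^{k-1}$ tips within $u_{k-1}$.

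Fix a type $k$. Independently color each rail red with probability $2^{-k-1}$, blue with probability $2^{-k-1}$, and leave it uncolored otherwise. An encounter *succeeds* if:

- exactly one tip within $u_k$ of $x$ is colored, and it is red and within $u_{k-1}$ of $x$;
- some tip within $u_{k-1}$ of $y$ is blue.

These events are independent, with probabilities at least $1/16$ and $1/5$. The total length $W$ of the colored rails has expectation $2^{-k}\mu(L)$. Since $\sum_kk^32^{-k}$ converges, it suffices to prove, for each coloring, that the successful radii sum to $O(k^3W)$.

For a successful encounter, let $z$ be the position of its red tip, and let $\rho=r/(10k^2)$. All other colored tips, and $s$, are at distance at least $\rho$ from $z$. The points $z$ of two encounters of radius $r$ are at least $r/2$ apart at the later moment.

**Disjoint periods.** The *period* of the encounter runs from its moment until the first moment when one of the following occurs:

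- (a) a blue tip is within $\rho/100$ of its red tip;
- (b) its red tip has advanced by $\rho/100$;
- (c) the growth process ends.

Consider the encounters of radius $r'\le r$ that have the same red rail and whose periods meet this one. They start within $\rho/100$ of $z$ along the rail and are spaced at least $r'/2$ apart. So for each $r'$ their radii sum to $O(r)$.

If $(\Lambda+1)r'\le\rho/100$, there are at most two of them. Indeed, one that starts before the period starts within $r'/1000$ of $z$. One that starts during the period triggers (a) before the tip moves again.

Summing over $r'$ gives total radius $O(kr)$. Choosing greedily by decreasing radius, we therefore keep an $\Omega(1/k)$ fraction of the total radius and make the periods on each red rail disjoint. It remains to show that $\sum\rho=O(W)$ for this subfamily. For periods ending by (b), this follows from disjointness. At most one period per rail ends by (c), and its $\rho$ is at most the length of that rail.

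**Periods ending by (a).** Maintain an auxiliary graph $A$ consisting of the colored rails up to their tips, together with shortcuts defined below. Distances in $A$ will be at least the true distances, and $(*)$ holds in $A$ as well. Also maintain a tree $T\subseteq A$ that contains all colored tips and has only tips as leaves. Initially $T=\{s\}$, and $T$ is extended whenever a tip advances.

Suppose a period ends by (a), with red tip $z'$ and blue tip $y'$. The $T$-path from $z'$ to $y'$ first follows the red rail back to $z$, because the periods on this rail are disjoint. It then stays in the part of $A$ that existed when the period began, until it reaches the position that another tip had at that time.

So this path contains a subpath $P$ along which the distance from $z$, in that earlier graph, runs from $\rho/4$ to $\rho/2$ and stays between these values. In $A$, the points of $P$ are within $\rho$ of $z'$. They also remain at least $\rho/4$ from all tips forever.

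If $P$ contains a branch point of $T$, charge $\rho$ to that point. Otherwise, extend $P$ to a maximal path $P^*\subseteq T$ with no tip or branch point in its interior. Add a shortcut $z'y'$ of length $\rho/100$ to $A$, and exchange $P^*$ for it in $T$. This shortens $T$ by at least $0.96|P^*|$. At the end, therefore,
$$|T|+0.96\sum|P^*|\le W.\tag{6}$$

By separation, a point is charged at most once per radius. Its total charge is thus at most eight times its distance in $A$ from the tips. A point ceases to be a branch point only as an end of some $P^*$, and is then within $|P^*|+\rho\le5|P^*|$ of a tip. The branch points of the final tree can be joined to leaves by edge-disjoint paths. So all charges total at most $80\sum|P^*|+8|T|$. Each exchange has $\rho\le4|P^*|$, and (6) completes the proof. ∎

### 4.2 Proof of Theorem 2.4

Consider each portal $(x,r)$ at the moment just before its rung is inserted. As above, discard the portals closer than $r/2$ to $s$.

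If some tip is at distance between $r/100$ and $r/4$ from $x$, pair it with $x$. These pairs form a separated family of encounters of radius $r/128$, with $\Lambda=32$, so Lemma 4.1 bounds them. For every remaining portal, the points at distance between $r/16$ and $r/8$ from $x$ are at least $r/20$ from all tips.

**Assigning paths.** For each rail, maintain a path $Q$ from $s$ to its tip, and extend it as the tip advances. At each portal on the rail, replace $Q$ by a shortest such path $Q'$, where edges outside $Q$ count twice. Then $|Q'|+|Q'\setminus Q|\le|Q|$. Hence all edges ever used by these paths have total length at most $2\mu(L)$. Also, each subpath of $Q'$ is at most twice as long as the distance between its ends.

Let $U_x$ be a subpath of $Q'$ along which the distance from $x$ runs from $r/16$ to $r/8$ and stays between these values. From now on we measure distances in the complete ladder. By $(*)$:

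- (i) the paths of distinct portals of radius $r$ are at least $r/20$ apart;
- (ii) two points of $U_x$ at distance $a<r/20$ are joined within $U_x$ by a subpath of length at most $2a$.

**Comparing radii.** Split the radii into $O(1)$ families, within which distinct radii differ by a factor of at least $1000\Lambda$. Scan the portals of one family by decreasing radius. *Accept* $(x,r)$ if $U_x$ is more than $r/100$ from all previously accepted paths. Accepted paths are disjoint and have length at least $r/16$, so their radii sum to at most $32\mu(L)$.

Among the rejected portals of each radius $r$, choose a maximal subset with pairwise distances at least $3\Lambda r$. Their rungs form a separated family of encounters. By Lemma 4.1, it now suffices to show that only $O(1)$ rejected portals of radius $r$ lie within $3\Lambda r$ of any chosen one.

Each such portal $x$ has a point $z_x$ on an accepted path within $r/100$ of $U_x$. By (i), that path has a larger radius. The points $z_x$ are within $7\Lambda r$ of one another, whereas distinct accepted paths of larger radii are more than $10\Lambda r$ apart. So all $z_x$ lie on one path, and by (ii) on a subpath of length at most $14\Lambda r$. By (i), they are at least $3r/100$ apart. Hence there are $O(1)$ of them. ∎

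## 5 Balancing short and long rows together

This section proves Theorem 2.5. Sign requests enforce the first bound. They are rare, but their effects on a long row could all point the same way. Mean requests cancel this drift and enforce the second bound.

Put $\eta_t=\xi_t-m_t$, so that $|\eta_t|\le8$. Call a step *forced* if a sign is requested, and *free* otherwise. On free steps, $\eta_t$ has conditional mean zero.

### 5.1 Choosing the signs

A *monitor* has a support in $S$ and a value, initially $1$. At step $t$ its value is multiplied by $1+\gamma\eta_t$. Here $\gamma$ is known before the reply, satisfies $|\gamma|\le1/16$, and is zero outside the support. We use two levels of monitors, with parameters
$$D_1=\lceil(\log\log n)^{82}\rceil,\qquad h_1=\lceil\log\log n\rceil,\qquad\Theta_1=D_1^{151},$$
$$D_2=D_1^{10h_1},\qquad h_2=\lceil\log^2n\rceil,\qquad\Theta_2=D_2^{10}.$$
Note that $2h_2\le D_2=\ell^{o(1)}$.

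At level $j$, every support will have size at most $D_j$, and every step will lie in at most $D_j$ supports. Two monitors of one level are *adjacent* if their supports meet. A *cluster* is a set of $h_j$ monitors with disjoint supports that is connected in the fourth power of the adjacency graph. By the standard count of connected sets, a monitor lies in at most $(eD_j^8)^{h_j}\le D_j^{9h_j}$ clusters.

Each forced step will *belong* to one level. Write the value of a level-$j$ monitor as the product of its *inner part*, made of the factors from steps belonging to level $j$, and its *outer part*, made of all other factors. The monitor is *alarmed* once its outer part reaches $\Theta_j$.

- **Level 1.** Split every row into blocks of size at most $D_1$. A block $c$ has two monitors, with $\gamma=\pm\lambda c(t)$ and $\lambda=\frac1{16}\min\{1,\sqrt{K/|c|}\}$.
- **Level 2.** Each level-1 cluster has one monitor, whose value is the product of the outer parts of its members. There are at most $nD_2$ of these.

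A step is forced exactly when it lies in the support of an alarmed monitor. It then belongs to the lowest level that has such a monitor. The sum of the inner parts at that level is affine in $\xi_t$, and the player requests a sign for which this sum cannot increase.

After an alarm, the outer part never changes again. For level 2, this uses that steps belonging to level 1 leave all level-2 values unchanged. So outer parts at level $j$ stay below $2\Theta_j$.

**Lemma 5.1.** *If no level-$j$ cluster becomes entirely alarmed, then every level-$j$ monitor ends with value at most $2\Theta_jh_jD_j^4$.*

*Proof.* Link two level-$j$ monitors if they share a step belonging to level $j$. In each resulting component, the sum of the inner parts never increases. It therefore suffices to bound the size of a component that contains such a step.

Every member of the component is adjacent to an alarmed member, and the alarmed members are connected in the square of the adjacency graph. A maximal family of alarmed members with disjoint supports is thus connected in the fourth power. So it has fewer than $h_j$ members. The whole component lies within distance two of this family, and has size at most $h_jD_j^4$. ∎

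Outer parts at level 2 change only on free steps, so their product over a cluster is a martingale. By Markov's inequality, some level-2 cluster becomes entirely alarmed with probability at most
$$nD_2\cdot D_2^{9h_2}\cdot\Theta_2^{-h_2}=n^{-\omega(1)}.$$
Otherwise, Lemma 5.1 bounds all final level-2 values by $D_2^{15}<\Theta_1^{h_1}$. Then no level-1 cluster is entirely alarmed. Applying the lemma again, all level-1 values are at most $D_1^{O(1)}=e^{O(K)}$.

Since $\log(1+y)\ge y-y^2$ for $|y|\le1/2$, every block with $|c|\ge K$ satisfies $|\sum_tc(t)\eta_t|=O(\sqrt{K|c|})$. For smaller blocks this bound is trivial. Summing over the blocks of a row $c$ and adding the means gives
$$\Big|\sum_tc(t)\xi_t\Big|\le O\big(\sqrt{K|c|}\big)+O\big(|c|\sqrt{K/D_1}\big)+\beta|c|.$$
This proves the first bound of Theorem 2.5, for any choice of the means.

### 5.2 Choosing the means

Now split every row into blocks of size at most $\ell^2$, and include each block with both signs. Split each signed block into at most $\ell$ consecutive *segments* of size at most $\ell$. There are at most $n^2$ segments. Let $c_I$ be the coefficient vector of segment $I$, and let $F$ be the set of forced steps.

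The next lemma says that no combination of segments can concentrate on $F$. It holds for all weights at once, so the weights may depend on the run.

**Lemma 5.2.** *With high probability, for all weights $\omega_I\ge0$, the vector $G=\sum_I\omega_Ic_I$ satisfies*
$$8\sum_{t\in F}|G(t)|\le\beta\sum_{t\in S}|G(t)|+\ell^{1/2+o(1)}\sum_I\omega_I.$$

*Proof.* For a level-$j$ monitor $A$, take the product of its factors on free steps only, and stop it when it first reaches $\Theta_j$. Dividing by $2\Theta_j$ gives a martingale in $[0,1]$. Let $Y_A^0$ be its initial value and $Y_A$ its final value.

The *zone* of a level-1 monitor is its support. The zone of a level-2 monitor is the union of all level-1 supports that meet its support. Every forced step lies in the zone of some $A$ with $Y_A\ge1/2$. Indeed, this is clear for a level-2 alarm. A level-1 alarm either arises from free steps alone, or its support contains a step belonging to level 2. Thus
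$$\mathbf 1_F(t)\le2\sum_{A:\,t\in\operatorname{zone}(A)}Y_A,\qquad 2\sum_{A:\,t\in\operatorname{zone}(A)}Y^0_A\le\frac{D_1}{\Theta_1}+\frac{D_1^2D_2}{\Theta_2}\le\frac\beta8 .$$
It remains to bound the sum of $(Y_A-Y_A^0)|G(t)|$ over all pairs $(A,t)$ with $t\in\operatorname{zone}(A)$.

Greedily partition these pairs into $D_2^{O(1)}=\ell^{o(1)}$ families, such that within a family the supports are disjoint and the steps are distinct. For one family $(A_i,t_i)_i$, define on the cube $-1\le y_i\le1$ the convex functions
$$Z(y)=\max_{\omega\ge0,\ \sum\omega_I=1}\ \sum_iy_i\Big|\sum_I\omega_Ic_I(t_i)\Big|,\qquad f(y)=e^{Z(y)/(2\sqrt\ell)}.$$
By convexity, $f$ is at most the multilinear function $\tilde f$ that agrees with it on the vertices of the cube. During the run, at most one of the martingales of the family moves in each step. So $\tilde f$, evaluated at their displacements, is a martingale. For $y_i=Y_{A_i}-Y^0_{A_i}$, this gives
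$$\mathbb E f(y)\le\tilde f(0)=\mathbb Ef(\delta),$$
where $\delta$ is a vector of independent uniform signs.

We use the contraction principle [LT91, Theorem 4.12]. For a bounded set $\mathcal U$ of vectors and a convex increasing function $\Phi$ on $[0,\infty)$, it gives
$$\mathbb E\,\Phi\Big(\tfrac12\sup_{u\in\mathcal U}\Big|\sum_i\delta_i|u_i|\Big|\Big)\le\mathbb E\,\Phi\Big(\sup_{u\in\mathcal U}\Big|\sum_i\delta_iu_i\Big|\Big).$$
In our case the right-hand supremum is attained at a single segment. Hence
$$\mathbb Ef(\delta)\le\sum_I\mathbb E\exp\Big(\ell^{-1/2}\Big|\sum_i\delta_ic_I(t_i)\Big|\Big)\le4n^2.$$
So $Z(y)\le2\sqrt\ell\log^2n$ with high probability. Summing over the families proves the lemma. ∎

*Proof of the second bound in Theorem 2.5.* Each signed block has a weight, initially $1$. The weight stays constant during a segment $I$, where we call it $\omega_I$. At the end of $I$, it is multiplied by the positive number
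$$1+\ell^{-7/4}\sum_tc_I(t)\xi_t-\ell^{-1}.$$
Let $G=\sum_I\omega_Ic_I$. The entry $G(t)$ is known before step $t$. On a free step, the player requests the mean $m_t=-\beta\operatorname{sign}G(t)$.

By Azuma's inequality, with high probability $|\sum_{t\notin F}c_I(t)\eta_t|\le\sqrt\ell\log^2n$ for all $I$. Together with Lemma 5.2, this yields
$$\sum_tG(t)\xi_t\le\sqrt\ell\log^2n\sum_I\omega_I-\beta\sum_t|G(t)|+8\sum_{t\in F}|G(t)|\le\ell^{3/4}\sum_I\omega_I.$$
Over the whole run, the sum of the block weights changes by exactly
$$\ell^{-7/4}\sum_tG(t)\xi_t-\ell^{-1}\sum_I\omega_I,$$
which is therefore nonpositive. So every final weight is at most $n^2$.

By $\log(1+y)\ge y-y^2$, a signed block with total $X=\sum_tc(t)\xi_t$ has final weight at least $\exp(\ell^{-7/4}X-2)$. Hence
$$X\le\ell^{7/4}(2+2\log n)\le\ell^2/(\log n)^{40}.$$
A row $c$ has at most $|c|/\ell^2+1$ blocks, and the bound follows. ∎

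## 6 Concluding remarks

This paper gives neither a constant-factor approximation nor a two-sided rounding for general acyclic networks.

The geometric part of the proof loses only constant factors. The three logarithms arise as follows. The mean requests control rows only from size about $\ell^2$ onward. Contracting up to that size multiplies costs by a power of $\log\log n$. The bias $\beta$, and with it the frequency of forced steps, must therefore be an inverse power of $\log\log n$. Our analysis makes alarms that rare by using $K=\Theta(\log\log\log n)$ rungs per portal.

The parameter $K$ enters the rest of the argument only through Theorem 2.5. Any efficient player with $\sum_c\tau_c\operatorname{cost}(\varphi_c)\le r|S|/80$ for the rows of Section 3.4, built with constant $K$, would give a constant-factor approximation.
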